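\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Blow-up for the Gravity Wave Kinetic Equation]{Finite-Time Blow-up of All Isotropic Solutions to the Kinetic Equation for Gravity Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Hasselmann's four-wave kinetic equation for gravity waves on deep water, with dispersion $\omega(p)=|p|^{1/2}$ on $\R^2$ and the exact interaction coefficient. We prove that every nonzero, nonnegative, isotropic $C^1$ datum with enough polynomial decay leads to blow-up in finite time. No condition is imposed on its size or shape. The singularity is a transfer to high frequencies: the moment $\int|p|^{15/2}f\,dp$ becomes unbounded, while wave action and energy are conserved. The mechanism is the scale-invariant diffusion that long waves exert on short waves. We capture it through a transport inequality for small powers of the spectrum.
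\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction of the Problem}
\ \par
The central prediction of wave turbulence theory is that resonant interactions carry energy to small scales. The best known example is the ocean surface. Its spectrum is modeled by the kinetic equation of Hasselmann \cite{Has}, on which wave forecasting is based. The stationary cascade spectrum $|p|^{-4}$ of this equation holds only a finite amount of energy at high frequencies. For such \emph{finite capacity} systems, physicists expect the cascade to reach infinite frequency in finite time \cite{FS,ZLF}. Rapidly decaying solutions should therefore break down.

Much of the rigorous work on four-wave equations with growing kernels is local in time. After the theory of Germain, Ionescu, and Tran for bounded kernels \cite{GIT}, Ampatzoglou and L\'eger \cite{AL} and Zhu \cite{Zhu} studied the thresholds for well-posedness in weighted $L^\infty$ spaces, the latter for $\omega(p)=|p|^a$ with $1\le a\le5$ in dimension three. For Hasselmann's equation, local solutions were constructed by Pan and Wu \cite{PW}. Deng, Ionescu, and Pusateri \cite{DIP} then proved local well-posedness in weighted Sobolev spaces. These results do not decide whether the solutions are global. The lifespan also matters for the derivation problem: for the cubic Schr\"odinger equation, the kinetic limit is known to hold for as long as the kinetic solution stays smooth \cite{DH}.

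Singularities and cascades have been established for other isotropic models. Escobedo and Vel\'azquez \cite{EV} proved blow-up and condensation for the Schr\"odinger kinetic equation, and Luo and Liu \cite{LL} found the condensation threshold for its quasilinear version. Energy cascades were obtained by Soffer and Tran \cite{SoT} for three-wave equations, and by Staffilani and Tran \cite{ST1,ST2} for four-wave and mixed equations. These works exploit sign properties of explicit isotropic kernels, typically against convex test functions. We know of no such property for water waves.

In this paper we prove that the lifespan of Hasselmann's equation is finite for every nontrivial regular isotropic datum. To our knowledge, this is the first proof of singularity formation for this equation.

\subsection{The Model}
\ \par
Let $p_0=p\in\R^2$, $\omega_j=|p_j|^{1/2}$ and $f_j=f(t,p_j)$. Hasselmann's equation is
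\begin{equation}\label{eq}
\begin{aligned}
\partial_tf=\iiint_{\R^6}\mathsf T^2\,&\big(f_1f_2f_3+ff_2f_3-ff_1f_2-ff_1f_3\big)\\
&\times\delta(p_0+p_1-p_2-p_3)\,\delta(\omega_0+\omega_1-\omega_2-\omega_3)\,dp_1dp_2dp_3 .
\end{aligned}
\end{equation}
To write the coefficient, let $(\Omega_j,q_j)\triangleq(\omega_j,p_j)$ for $j=0,1$ and $(\Omega_j,q_j)\triangleq(-\omega_j,-p_j)$ for $j=2,3$. Set
$$a_{ij}\triangleq1-\frac{q_i\cdot q_j}{|q_i||q_j|},\qquad\Sigma_{ij}\triangleq(\Omega_i+\Omega_j)^2,$$
$$N_{ij|kl}\triangleq(2-a_{ij})(2-a_{kl})+2\Sigma_{ij}\Big(\frac{a_{ij}}{\Omega_k\Omega_l}+\frac{a_{kl}}{\Omega_i\Omega_j}\Big)-\frac{4\Sigma_{ij}a_{ij}a_{kl}}{\Sigma_{ij}-|q_i+q_j|}.$$
Then, on the resonant manifold,
\begin{equation}\label{T}
\mathsf T\triangleq(\omega_0\omega_1\omega_2\omega_3)^{3/2}\mathcal N,\qquad\mathcal N\triangleq-12+N_{01|23}+N_{02|13}+N_{03|12}.
\end{equation}
This is the standard deep-water coefficient \cite[Appendix B]{PRZ}, with its terms regrouped and a constant absorbed into time. It is invariant under $0\leftrightarrow1$, under $2\leftrightarrow3$, and under $(0,1)\leftrightarrow(2,3)$.

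We regard an isotropic (radial) function as a function of the frequency $x=|p|^{1/2}>0$, so that $dp=4\pi x^3dx$. Let $H_n$ be the space of such functions with
$$\|f\|_n^2\triangleq\int_0^\infty\ang x^{2n}f^2\,x^3dx<\infty .$$

\begin{definition}
A \emph{strong solution} on $[0,T)$ is a nonnegative isotropic function $f\in C([0,T);H_{12})\cap C^1([0,T);H_8)$ which satisfies \eqref{eq}.
\end{definition}

\subsection{Main Results}
\ \par
The assumption on the initial datum is the following.
\begin{enumerate}[label=(H)]
\item $f_{\rm in}\in C^1(\R^2)$ is isotropic, $f_{\rm in}\ge0$, $f_{\rm in}\not\equiv0$, and $\sup_p\ang p^{12}\big(f_{\rm in}+|\nabla f_{\rm in}|\big)<\infty$.
\end{enumerate}

\begin{theorem}\label{main}
Assume {\rm(H)}. Then \eqref{eq} has a unique maximal strong solution on an interval $[0,T^*)$ with $f(0)=f_{\rm in}$. It conserves the wave action $\int f\,dp$ and the energy $\int\omega f\,dp$. Moreover:
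\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item $T^*<\infty$;
\item $\displaystyle\int_0^{T^*}\!\!\int_{\R^2}|p|^{15/2}f^2\,dp\,dt=\infty$;
\item $\displaystyle\limsup_{t\uparrow T^*}\int_{\R^2}|p|^{15/2}f(t,p)\,dp=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem covers all nonzero, nonnegative, isotropic Schwartz data, including arbitrarily small ones with compact support. For such data the solution of \cite{DIP} is isotropic by uniqueness, so it is a strong solution in our sense. Hence it is never global.
\end{remark}

\begin{remark}
Equation \eqref{eq} is invariant under $f\mapsto\lambda^{19/4}f(t,\lambda p)$, and so is the quantity in (ii). By (i) and (ii), the norm $\|\ang p^rf(t)\|_{L^\infty}$ is unbounded on $[0,T^*)$ for every $r>19/4$. Statement (iii) shows that the singularity involves unbounded frequencies. It cannot consist only of concentration in a bounded region, because the wave action is conserved.
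\end{remark}

\begin{remark}
Isotropy is used in an essential way, and we make no claim about general directional spectra. We also do not continue the solution beyond $T^*$, so we do not prove that the spectrum $|p|^{-4}$ forms.
\end{remark}

\subsubsection{First Reduction}
\ \par
For isotropic functions the angles can be integrated out. We use the symmetry $2\leftrightarrow3$ to arrange that $\omega_3$ is closer to $\omega_0$ than $\omega_2$ is. We then write
$$\omega_0=x,\quad\omega_3=x+s,\quad\omega_1=z_+,\quad\omega_2=z_-,\qquad z_\pm\triangleq z\pm\tfrac s2,\quad X\triangleq x+\tfrac s2 .$$
The nonlinearity equals $f_1f_2(f_3-f)+ff_3(f_2-f_1)$. Thus \eqref{eq} becomes
\begin{equation}\label{red}
\partial_tf=\mathcal A_ff,\qquad\mathcal A_fk(x)\triangleq x^{-3}\int J(x+\tfrac s2,s)\big(k(x+s)-k(x)\big)ds+\gamma(x)k(x),
\end{equation}
where
\begin{equation}\label{Jg}
\begin{aligned}
J(X,s)&\triangleq\int W(X,z,s)f(z_+)f(z_-)\,dz,\\
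\gamma(x)&\triangleq x^{-3}\iint W(x+\tfrac s2,z,s)f(x+s)\big(f(z_-)-f(z_+)\big)dz\,ds .
\end{aligned}
\end{equation}
The first part of $\mathcal A_f$ is a symmetric jump operator. This kind of splitting into a dissipative part and a bounded part is due to Pan and Wu \cite{PW}. The next proposition, proved in Chapter 6, lists the properties of $W$ that we use.

\begin{prop}\label{kernel}
The kernel satisfies $W(X,z,s)=W(z,X,s)=W(X,z,-s)\ge0$. For $z<X$,
$$W=X^8z^{12}\Psi(\eps,\sigma),\qquad\eps\triangleq\frac zX,\quad\sigma\triangleq\frac{sX}{z^2},$$
and the following statements hold.
\begin{enumerate}[label=(K\arabic*),itemsep=4pt]
\item $\Psi$ vanishes unless $|s|\le\frac23z$ and $|\sigma|\le\frac{10}9$. On this set $\Psi\lesssim\log(4/|\sigma|)$.
\item As $\eps\to0$, $\sigma^2\Psi(\eps,\sigma)$ converges uniformly to a continuous function $\psi_0(\sigma)$. For small $\eps$ and $0<|\sigma|\le\frac12$ we have $\Psi\gtrsim1$.
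\item There is $\sigma_0>0$ such that $\Psi>0$ whenever $0<|\sigma|\le\sigma_0$ and $|s|<X-z$.
\item Extend $w(x,z,s)\triangleq x^{-3}W(x+\frac s2,z,s)$ by zero to $\R^3$. For $R\ge1$ and $e\in\R^3$ with $|e|\le1$,
$$\int_{B_R}|w(\cdot+e)-w|\lesssim R^{20}|e|^{1/9}.$$
\end{enumerate}
\end{prop}

\subsubsection{Outline of the Proof}
\ \par
Let $y=\log x$. It is known in the physics literature that long waves act on short waves by diffusion \cite{Zak,KNPS}. In our variables the heuristic picture is
$$\partial_tf\approx e^{-4y}\partial_y\big(e^{4y}D\,\partial_yf\big)+\gamma f .$$
The coefficient $D(t,y)$ collects contributions from \emph{all} scales below $y$, with no decay in the separation of scales. In contrast, $\gamma$ essentially feels only scales near $y$. We construct a function $\rho(t,y)$, increasing in $y$, such that $D\approx\kappa\rho$ for a constant $\kappa>0$. Both $\gamma$ and the error in this approximation are controlled by $\partial_y\rho$. On a window of $L$ scales the errors therefore add up to roughly $\rho$, while the diffusion contributes $L\rho$.

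To exploit this we use $\Phi=(x^{9/2}f)^{1/L}$. The exponent $9/2$ lies between the exponent $4$ of wave action and the exponent $5$ of energy. Because $9/2<5$, the conservation laws give $\int\Phi\,dy\lesssim L$. Because $9/2>4$, the diffusion makes $\int\Phi\,dy$ grow at the relative rate $\rho/L$. This leads to a bound $\int_0^T\rho(t,L)\,dt\lesssim L$ which is uniform in $T<T^*$. The conservation laws also bound $\rho$ from below, so $T^*$ is finite.

The use of small powers of a supersolution goes back to Moser \cite{Mos}. We also add an artificial drift at a quadratic cost, which is a standard idea in large deviation theory; see for instance \cite{DV}.

\subsection{Challenges}
\ \par
The first difficulty is that the diffusion can degenerate. A spectrum concentrated on thin rings produces almost no diffusion on some range of scales. We show that this can only happen where $\rho$ increases by a large factor. The resulting loss is small relative to the value of $\rho$ at a higher scale. We absorb it by a continuity argument that treats all scales at once.

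The second difficulty is that $\int\Phi\,dy$ must first become comparable to $L$, although the datum may have no tail at all. We measure time by the quantity in Theorem \ref{main}(ii). In this clock, both large amplitudes and fine structure spread in $y$ with finite speed. Ahead of the resulting front the diffusion is nondegenerate, and there we build the required tail.

\subsection{Notations}
\ \par
The constants $c,C$, and those implied by $\lesssim$, $\gtrsim$ and $\sim$, are independent of the solution. Dependence on the datum is always stated. Sums over $Z$ run over $2^{\mathbb Z}$. Functions of $x$ are also viewed as functions of $y=\log x$, and a prime on such a function denotes $\partial_y$. We set
$$u\triangleq x^9f,\qquad\rho_\infty(t)\triangleq\int_0^\infty u^2dx,\qquad\Lambda(t)\triangleq\int_0^t\rho_\infty,\qquad\mu_Z\triangleq Z^{-1/2}\int_{x\sim Z}u\,dx .$$
Thus Theorem \ref{main}(ii) says that $\Lambda(T^*)=\infty$. Note that $\rho_\infty\le\|f\|_8^2$.

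\subsection{Plan of the Article}
\ \par
Chapter 2 contains the local theory and a continuation criterion. In Chapter 3 we construct $\rho$ and compare it with the jump rates. Chapter 4 proves the transport inequality for $\Phi$, and Chapter 5 deduces the blow-up. Chapter 6 contains the proof of Proposition \ref{kernel} and an elementary two-point inequality.

\section{Proof of Local Well-posedness}

We begin with bounds on the coefficients of $\mathcal A_f$. Let $\nu(x)\triangleq x^{-3}\int J(x+\frac s2,s)\,ds$ be the total jump rate, and let $\mathcal M\triangleq\int\ang x^{15}f\,x^3dx$.

\begin{lemma}\label{coef}
For $f\ge0$ we have
\begin{gather}
\nu(x)\lesssim x^4\|f\|_8^2,\qquad x^{-5}\int s^2J(x+\tfrac s2,s)\,ds+\|\gamma\|_{L^\infty}\lesssim\rho_\infty,\label{c1}\\
\Big(\int_{x\sim X}\gamma^2\,\frac{dx}x\Big)^{1/2}\lesssim\sum_Z\min\Big(\frac ZX,\frac XZ\Big)\mu_X\mu_Z,\label{c2}\\
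\|\gamma\|_{L^\infty}\lesssim(1+\mathcal M)^2\log(2+\|f\|_{L^\infty}).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
Let $x\sim X$ and $z\sim Z$. Put $\ell\triangleq\min(X,Z)^2/\max(X,Z)$ and $\mathsf L(r)\triangleq\log_+(C/|r|)$. By (K1),
$$W\lesssim\max(X,Z)^8\min(X,Z)^{12}\,\mathsf L(s/\ell),$$
and on the support of $W$ we have $x+s\sim X$ and $z_\pm\sim Z$. By Cauchy--Schwarz in $z$, the scale $Z$ contributes to $\nu$ at most
$$C\min\big((X/Z)^4,(X/Z)^{11}\big)\int_{z\sim Z}u^2dz .$$
Summing over $Z$ gives the bound on $\nu$. Multiplying by $(\ell/X)^2$ before summing gives the bound on the second moment of $J$.

Next let $u_X\triangleq u\one_{x\sim X}$. Integrating first in $z$, we find
$$|\gamma(x)|\lesssim\sum_Z\min\big((Z/X)^{9/2},X/Z\big)\,\mu_Z\,\ell^{-1/2}\int\mathsf L(s/\ell)\,u_X(x+s)\,ds .$$
The function $\ell^{-1/2}\mathsf L(\cdot/\ell)$ has bounded $L^2$ norm. Hence Cauchy--Schwarz gives the bound on $\gamma$ in \eqref{c1}, and Young's inequality $L^2*L^1\subset L^2$ gives \eqref{c2}.

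Finally, split the $s$-integral at $|s|=\eta\ell$, where $0<\eta<1$. It is at most $C\log(2/\eta)X^{1/2}\mu_X+C\eta^{1/2}X^{10}\|f\|_{L^\infty}$. The factors $\min((Z/X)^{9/2},X/Z)(X/\ell)^{1/2}$ have a bounded sum over $Z$, and $\mu_Z\lesssim\ang Z^{-1}\mathcal M$. The choice $\eta^{-1/2}=\ang X^{10}(2+\|f\|_{L^\infty})$ yields \eqref{c3}.
\end{proof}

No cancellation was used above, so \eqref{c1} also holds in bilinear form for inputs of any sign. By Schur's test,
\begin{equation}\label{tri}
\|(\mathcal A_f-\mathcal A_g)k\|_n\lesssim_n(\|f\|_8+\|g\|_8)\|f-g\|_8\|k\|_{n+4}.
\end{equation}
Now let $f\ge0$ and $\varpi\triangleq\min(\ang x,R)^n$. Writing $\pm$ for values at $X\pm\frac s2$, we have
$$-(k_+-k_-)(\varpi_+^2k_+-\varpi_-^2k_-)=-(\varpi_+k_+-\varpi_-k_-)^2+(\varpi_+-\varpi_-)^2k_+k_- .$$
Since $J$ is even in $s$ and $|\varpi_+-\varpi_-|\lesssim_n\varpi_\pm|s|/X$, \eqref{c1} gives, uniformly in $R$,
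\begin{equation}\label{diss}
\int\varpi^2\,k\,\mathcal A_fk\;x^3dx\le C_n\rho_\infty\int\varpi^2k^2x^3dx .
\end{equation}

\begin{theorem}\label{lwp}
Assume {\rm(H)}. There is a unique maximal strong solution. It conserves wave action and energy, and
\begin{equation}\label{apriori}
\|f(t)\|_{20}\le e^{C\Lambda(t)}\|f_{\rm in}\|_{20},\qquad\|f(t)\|_{L^\infty}\le\|f_{\rm in}\|_{L^\infty}\exp\int_0^t\|\gamma\|_{L^\infty}.
\end{equation}
If $T^*<\infty$, then $\Lambda(T^*)=\infty$.
\end{theorem}

\begin{proof}
Replace $W$ by $W\one_{\{X,z\le R\}}$. The nonlinearity becomes a bounded trilinear map on $H_{20}$. It is the sum of a positivity-preserving term and $(\gamma-\nu)f$, with $\gamma-\nu$ bounded. So each nonnegative datum in $H_{20}$ has a nonnegative local solution $f^R$. By \eqref{diss} with $n=8$ and $n=20$, these solutions exist and are bounded in $H_{20}$ for a time $\gtrsim\|f_{\rm in}\|_8^{-2}$, uniformly in $R$.

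The difference of two solutions obeys
$$\partial_t(f-g)=\mathcal A_f(f-g)+(\mathcal A_f-\mathcal A_g)g,$$
and we estimate it in $H_8$ by \eqref{diss} and \eqref{tri}. Passing from the truncation $R$ to a larger one adds a source of size $O(R^{-1})$ in $H_8$, since one input then has frequency $\gtrsim R$. Hence $f^R$ converges in $C_tH_8$, and by interpolation in $C_tH_{12}$, to a strong solution. The same difference estimate proves uniqueness.

The conservation laws follow from the usual symmetrization, the integrals being absolutely convergent by \eqref{c1}. The first bound in \eqref{apriori} follows from \eqref{diss}, and it implies the continuation criterion. For the second bound, call its right side $M(t)$ and test \eqref{red} with $(f-M)_+$. The jump term is nonpositive, so $\frac d{dt}\|(f-M)_+\|_0^2\le2\|\gamma\|_{L^\infty}\|(f-M)_+\|_0^2$. Thus $f\le M$.
\end{proof}

From now on $f$ denotes this solution.

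\begin{lemma}\label{pos}
There is $\alpha>0$ such that, for every $t\in(0,T^*)$, $f(t,x)>0$ for almost every $x\ge\alpha$.
\end{lemma}

\begin{proof}
By \eqref{c1} and Duhamel's formula, $f(t,x)$ is bounded below by a positive multiple of
$$f_{\rm in}(x)+x^{-3}\int_0^t\!\!\int J(x+\tfrac s2,s)f(x+s)\,ds\,dt' .$$
In particular there is an interval $[\alpha,\beta]$ on which $f(t)>0$ almost everywhere for all $t>0$. Given such an interval, let $d\triangleq c(\beta-\alpha)$ with $c$ small, and consider
$$\beta\le x\le\beta+d,\qquad-3d\le s\le-2d,\qquad|z-\tfrac{\alpha+\beta}2|\le d .$$
Then $x+s$ and $z_\pm$ lie in $[\alpha,\beta]$, $|s|<X-z$, and $|\sigma|\le\sigma_0$. By (K3), positivity extends to $[\alpha,\beta+d]$. Iterating this step proves the lemma.
\end{proof}

\section{Blow-up Proof Part I -- the diffusion rate}

\subsection{A Monotone Rate}
\ \par
The natural variable for the long waves is the period $\xi=1/x$. Set
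$$v(\xi)\triangleq\xi^{-10}f(1/\xi)\one_{\xi>0},\qquad\phi_X(\xi)\triangleq Xe^{-X\xi}\one_{\xi>0},$$
so that $\|v\|_{L^2(\R)}^2=\rho_\infty$. With the unitary Fourier transform, define
\begin{equation}\label{P}
P[v](X)\triangleq\|\phi_X*v\|_{L^2}^2=\frac X2\iint e^{-X|\xi-\xi'|}v(\xi)v(\xi')\,d\xi d\xi'=\int\frac{X^2}{X^2+\zeta^2}|\widehat v(\zeta)|^2d\zeta .
\end{equation}
This quantity increases with $X$, and also with $v\ge0$. We write $P=P[v]$ and put
$$\rho(t,y)\triangleq\frac14\int e^{-|y-r|/2}P(e^r)\,dr,\qquad E_h(y)\triangleq\rho(y)-\rho(y-h).$$
Directly from the definition,
\begin{equation}\label{rho}
0\le\rho'\le\tfrac12\rho,\qquad|\rho''|\le\tfrac12\rho',\qquad P(e^y)\le2\rho(y),\qquad\rho(-\infty)=0,\qquad\rho(+\infty)=\rho_\infty .
\end{equation}
Moreover $\rho(y)=\int S(y-\log|\zeta|)|\widehat v|^2d\zeta$, where $S$ increases from $0$ to $1$ and $S'(r)\sim e^{-|r|/2}$. Hence, for $X=e^y$ and $h\ge1$,
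\begin{equation}\label{mult}
\rho'(y)\sim\int\min\Big(\frac{|\zeta|}X,\frac X{|\zeta|}\Big)^{\frac12}|\widehat v|^2d\zeta,\qquad
E_h(y)\sim\int\min\Big(\frac{e^h|\zeta|}X,1,\frac X{|\zeta|}\Big)^{\frac12}|\widehat v|^2d\zeta .
\end{equation}

\begin{lemma}\label{rate}
Let $X=e^y$ and $h\ge1$.
\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item For $\psi\in C_c^\infty(\R)$, $\big|\iint X\psi(X(\xi-\xi'))v(\xi)v(\xi')\,d\xi d\xi'-\rho(y)\int\psi\big|\lesssim_\psi\rho'(y)$.
\item For $K\ge1$, $P[v\one_{\xi\le Ke^h/X}](X)\lesssim_KE_h(y)$.
\item $\|\gamma\|_{L^2([y,y+1],\,dy)}\lesssim\rho'(y)$.
\item $\rho(t,0)\ge c_*$ on $[0,T^*)$, where $c_*>0$ depends only on the wave action and the energy.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The difference is a quadratic form in $v$ whose Fourier multiplier is $O(\min(|\zeta|/X,X/|\zeta|)^{1/2})$. Now use \eqref{mult}.

(ii) Let $\ell\triangleq Ke^h/X$ and $g\triangleq\phi_X*v$. The function $\phi_X*(v\one_{\xi\le\ell})$ is at most $g$, and it is a multiple of $e^{-X\xi}$ for $\xi\ge\ell$. Since $g$ vanishes on $\xi<0$,
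$$P[v\one_{\xi\le\ell}](X)\lesssim\int_0^{2\ell}g^2\le\|g-g(\cdot-2\ell)\|_{L^2}^2\lesssim\int\min(1,\ell^2\zeta^2)\frac{X^2}{X^2+\zeta^2}|\widehat v|^2d\zeta\lesssim_KE_h(y).$$

(iii) We have $\mu_Z\sim Z^{1/2}\int_{\xi\sim1/Z}v$. So \eqref{P} and (ii) with $h=1$ give
\begin{equation}\label{mu}
\mu_Z^2\lesssim\rho'(\log Z).
\end{equation}
Insert this in \eqref{c2}, and use $\rho'(r)\le e^{|r-y|/2}\rho'(y)$.

(iv) Let $\mathsf N\triangleq\int x^3f\,dx$ and $\mathsf E\triangleq\int x^4f\,dx$. At least half of the energy lies in $x\ge\mathsf E/(2\mathsf N)$. By \eqref{mu} and \eqref{rho},
$$\mathsf E\lesssim\sum_{Z\gtrsim\mathsf E/\mathsf N}Z^{-9/2}\mu_Z\lesssim\rho(t,0)^{1/2}\sum_{Z\gtrsim\mathsf E/\mathsf N}Z^{-9/2}\ang Z^{1/4}.\qedhere$$
\end{proof}

\subsection{Splitting of the Jump Kernel}
\ \par
Let $m(X,s)\triangleq\frac12X^{-5}s^2J(X,s)$. By \eqref{Jg},
\begin{equation}\label{m}
m(X,s)=\int X\psi\,\frac{u(z_+)u(z_-)}{z_+z_-}\,dz,\qquad\psi\triangleq\frac{s^2W(X,z,s)}{2X^6(z_+z_-)^8}.
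\end{equation}
With $\xi=1/z_-$ and $\xi'=1/z_+$ we have
$$\frac{u(z_+)u(z_-)}{z_+z_-}\,dz\,ds=v(\xi)v(\xi')\,d\xi d\xi',\qquad\varsigma\triangleq\frac{sX}{z_+z_-}=X(\xi-\xi').$$
By (K1), $\psi\lesssim\one_{|\varsigma|\le2}$, both for $z<X$ and for $z>X$. By (K2), as $z/X\to0$ we have $\psi=\frac12\psi_0(\varsigma)+o(1)$ uniformly, and $\psi\gtrsim\varsigma^2$ for $|\varsigma|\le\frac12$.

Let $\delta>0$ be a small absolute constant, to be fixed in Chapter 4. By the last two facts there are even functions $0\le\psi_-\le\psi_+$ in $C_c^\infty(\R)$ and a number $h_0$ such that
\begin{equation}\label{sand}
\begin{gathered}
\psi_-(\varsigma)\le\psi\le\psi_+(\varsigma)\quad\text{if }z\le e^{-h_0}X,\qquad\psi_-(\varsigma)\gtrsim\varsigma^2\quad\text{if }|\varsigma|\le\tfrac14,\\
\int(\psi_+-\psi_-)\le\delta\kappa,\qquad\text{where }\kappa\triangleq\int\psi_->0 .
\end{gathered}
\end{equation}
For $\psi_-$ one can take a convex combination of two functions: a smooth function lying strictly below $\frac12\psi_0$ on its support, and a small multiple of $\varsigma^2$ cut off to $|\varsigma|\le\frac12$.

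Fix a smooth $0\le\vartheta\le1$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For $h\ge h_0$, define $m_0$ by replacing $\psi$ in the integral \eqref{m} with $\psi_-(\varsigma)\vartheta(e^hz/X)$. Set
$$m_1\triangleq m-m_0\ge0,\qquad D(y)\triangleq\int m_0(e^y,s)\,ds .$$
Both $m_0$ and $m_1$ are even in $s$. The dependence on $h$ is not displayed.

\begin{lemma}\label{split}
If $h_0$ is large enough, then the following hold for $h\ge h_0$ and $x=e^y$.
\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item $m_0$ is supported in $|s|\le e^{-h}X$, and $\int\sup_{X\sim x}|(X\partial_X)^jm_0(X,s)|\,ds\lesssim\rho(y)$ for $j=0,1,2$.
\item $|D-\kappa\rho|\lesssim E_h$.
\item $\int m_1(x+\frac s2,s)\,ds\le2\delta\kappa\rho(y)+CE_h(y)$.
\item If $\rho(y-2h)\ge\rho(y+h)/h$, then $D(y)\gtrsim h^{-2}\rho(y-2h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On the support, $|s|\lesssim z^2/X\le e^{-2h}X$. The derivatives $(X\partial_X)^j$ of $X\psi_-\vartheta$ are bounded by $Cx\one_{x|\xi-\xi'|\le C}$. The integral is therefore $\lesssim P(x)\le2\rho(y)$.

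(ii) Without the cutoff $\vartheta$, this is Lemma \ref{rate}(i), since $\rho'\lesssim E_h$. The part removed by the cutoff has $\xi,\xi'\lesssim e^h/x$, so Lemma \ref{rate}(ii) bounds it by $CE_h$.

(iii) The region $z\ge e^{-h}x/4$ contributes at most $CE_h$, again by Lemma \ref{rate}(ii). In the remaining region $\vartheta=1$ and $\psi-\psi_-\le\psi_+-\psi_-$. As in (i), replacing $X=x+\frac s2$ by $x$ in this smooth majorant costs $Ce^{-h}\rho\le\delta\kappa\rho$. Now apply Lemma \ref{rate}(i) and \eqref{sand}.

(iv) Let $\ell\triangleq2e^h/x$, $v_1\triangleq v\one_{\xi>\ell}$ and $v_2\triangleq v-v_1$. By \eqref{P},
$$P[v_2](e^r)\le e^r\|v_2\|_{L^1}^2\lesssim e^r\ell\,P(1/\ell)\lesssim e^{r-y+h}\rho(y).$$
Thus $P(e^r)\le2P[v_1](x)+Ce^{r-y+h}\rho(y)$ for $r\le y-h$. In the integral defining $\rho(y-2h)$, the range $r\ge y-h$ contributes at most $e^{-h/2}\rho(y-h)$. Hence
$$\rho(y-2h)\le2P[v_1](x)+Ce^{-h/2}\rho(y).$$
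By the hypothesis, the last term can be absorbed. Partition $\R$ into intervals $I$ of length $1/(4x)$. Then
$$\rho(y-2h)\lesssim P[v_1](x)\lesssim x\sum_I\Big(\int_Iv_1\Big)^2\le x\iint_{x|\xi-\xi'|\le1/4}v_1(\xi)v_1(\xi')\,d\xi d\xi' .$$
For a fixed $c>0$ and large $h$, the pairs with $x|\xi-\xi'|\le c/h$ contribute at most
$$C\frac chP(hx/c)\le C\frac ch\rho(y+h)\le Cc\,\rho(y-2h).$$
They can be discarded if $c$ is small. On the remaining pairs $\vartheta=1$ and $\psi_-\gtrsim h^{-2}$, which proves (iv).
\end{proof}

\subsection{Finite Speed of Propagation}
\ \par
We next show that $\rho(t,y)$ is almost constant in $y$ beyond a multiple of $\Lambda(t)$.

\begin{lemma}\label{speed}
There are absolute constants $c,C>0$ and a constant $K=K(f_{\rm in})$ such that
$$\rho_\infty(t)-\rho(t,y)\le Ke^{C\Lambda(t)-cy}\qquad\text{for }y\ge0,\quad t<T^* .$$
\end{lemma}

\begin{proof}
We write $B$ for any quantity of the form $Ke^{C\Lambda(t)}$. By \eqref{apriori}, \eqref{c1} and Lemma \ref{rate}(iv), we have $\|f(t)\|_{20}+\|f(t)\|_{L^\infty}+t\le B$.

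\noindent\underline{Step 1. Translations in $L^1$.}\par
Let $g\triangleq x^3f$ and $k(x,s)\triangleq\int w(x,z,s)f(z_+)f(z_-)\,dz$. Extend $g$, $k$ and $\gamma$ by zero to $x\le0$. Then
$$\partial_tg(x)=\int\big[k(x-s,s)g(x-s)-k(x,s)g(x)\big]ds+\gamma(x)g(x).$$
A jump operator of this form is dissipative in $L^1(\R)$ for any rate $k\ge0$. Hence, for $|\eta|\le\frac12$, the difference $d\triangleq g(\cdot+\eta)-g$ satisfies
$$\frac d{dt}\|d\|_{L^1}\le\|\gamma\|_{L^\infty}\|d\|_{L^1}+2\iint|k(x+\eta,s)-k(x,s)|\,g(x)\,ds\,dx+\int|\gamma(x+\eta)-\gamma(x)|\,g(x)\,dx .$$
The last two terms each contain three factors of $f$. Split each factor at a frequency $R\ge1$. A term with a high factor is at most $B/R$. This follows from the bilinear form of \eqref{c1}, together with $\|f\one_{x>R}\|_8\le R^{-1}\|f\|_{20}$ and $\int\ang x^4g\,dx\lesssim\|f\|_8$.

If all factors are low, we bound them in $L^\infty$ and apply (K4) on a ball of radius $CR$. In the two terms of $\gamma$ we keep the arguments $x+s$ and $z_\mp$ of $f$ fixed, so that $w$ is translated by $(\eta,\mp\eta/2,-\eta)$. The result is at most $BR^{23}|\eta|^{1/9}$.

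By (H), $\|d(0)\|_{L^1}\le K|\eta|$. Taking $R$ to be a small negative power of $|\eta|$ and applying Gronwall's inequality, we obtain $\|d(t)\|_{L^1}\le B|\eta|^c$.

\noindent\underline{Step 2. Conclusion.}\par
Mollify $g$ at a scale $\eta$, and multiply the result by a smooth cutoff which equals $1$ on $[R^{-1},R]$ and is supported in $[(2R)^{-1},2R]$. Call this function $\widetilde g$, and let $\widetilde v(\xi)\triangleq\xi^{-7}\widetilde g(1/\xi)$. Step 1 and the bounds on $f$ give
$$\|v-\widetilde v\|_{L^2}^2=\int x^{12}|g-\widetilde g|^2dx\le B(R^{-1}+R^{15}\eta^c),\qquad\|\partial_\xi\widetilde v\|_{L^2}\le BR^C\eta^{-1}.$$
By \eqref{P}, $\rho_\infty-P(X)\le2\|v-\widetilde v\|_{L^2}^2+2X^{-2}\|\partial_\xi\widetilde v\|_{L^2}^2$. For $X\ge4$, choose $\eta=X^{-1/2}$ and let $R$ be a small power of $X$. We get $\rho_\infty-P(X)\le B\ang X^{-c}$, and this bound is trivial for $X\le4$. The lemma now follows from the definition of $\rho$.
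\end{proof}

\section{Blow-up Proof Part II -- the transport inequality}

For $0<\theta\le\frac1{10}$ and $y_1\le y_2$, set
$$\Phi\triangleq(x^{9/2}f)^\theta,\qquad\chi=\chi_{y_1,y_2}(y)\triangleq\frac1{(1+e^{y_1-y})(1+e^{y-y_2})},\qquad\mathcal F(t)\triangleq\int_\R\chi\Phi\,dy .$$
We have $|\chi'|\le\chi$ and $|\chi''|\le2\chi$. Also
\begin{equation}\label{chi}
\chi'=\chi_1-\chi_2,\qquad\chi_1\triangleq-\partial_{y_1}\chi,\quad\chi_2\triangleq\partial_{y_2}\chi,\qquad0\le\chi_j\le e^{-|y-y_j|}.
\end{equation}
The next proposition says that $\Phi$ may be transported with a velocity $V$ of our choice, at a cost of order $\theta$. If $V$ is close to $4D$, the cost turns into a gain.

\begin{prop}\label{transport}
On a compact subinterval of $[0,T^*)$, let $y_1(t)\le y_2(t)$ be $C^1$ and let $h(t)\ge h_0$ be continuous. Let $b(t,y)\ge0$ be measurable, with $b(t,\cdot)\in C_c^2(\R)$ and $b+|b'|+|b''|\le e^{h/10}$. Put $V\triangleq bD$. Then $\mathcal F$ is continuous and, in the time-integrated sense,
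\begin{equation}\label{TI}
\dot{\mathcal F}\ge\int\big[\partial_t\chi+(\chi V)'\big]\Phi\,dy+\theta\int\Big[\frac V2-\frac D4(4-b)^2-\kappa\rho\Big]\chi\Phi\,dy-C\int\mathcal E\,\chi\Phi\,dy,
\end{equation}
where
$$\mathcal E\triangleq\theta\Big[E_h+|\gamma|+(1+b)^2D\Big(\theta+\frac{|\chi'|}\chi\Big)\Big]+e^{-h/2}\rho .$$
\end{prop}

\begin{proof}
It suffices to prove \eqref{TI} with $\Phi=(x^{9/2}F)^\theta$, where $F\triangleq f+\eta$ and $\eta>0$. Indeed, the coefficients of $\Phi$ in \eqref{TI} are bounded by a multiple of $\chi$, $f$ is bounded, and $\chi x^{9\theta/2}\in L^1(dy)$. So we can let $\eta\to0$ by dominated convergence. The same domination gives the continuity of $\mathcal F$.

\noindent\underline{Step 1. Symmetrization.}\par
The jump operator annihilates constants, and $\gamma f\ge-|\gamma|F$. Let $x_\pm\triangleq X\pm\frac s2$ and $\tau\triangleq s/X$. We write $\pm$ for values at $x_\pm$, and functions without a subscript in a double integral are evaluated at $X$. Using \eqref{red} and the evenness of $J$, we get
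\begin{equation}\label{sym}
\dot{\mathcal F}\ge\int\big(\partial_t\chi-\theta|\gamma|\chi\big)\Phi\,dy+\theta\iint(m_0+m_1)\frac Q{\tau^2}\,ds\,\frac{dX}X,
\end{equation}
where
\begin{equation}\label{Q}
Q\triangleq\chi_-\Phi_-\Big(\frac X{x_-}\Big)^4\Big(\frac{F_+}{F_-}-1\Big)+\chi_+\Phi_+\Big(\frac X{x_+}\Big)^4\Big(\frac{F_-}{F_+}-1\Big).
\end{equation}
The integrals converge absolutely, by \eqref{c1} and because $F\ge\eta$ and $F_+-F_-=f_+-f_-$.

\noindent\underline{Step 2. The rough part $m_1$.}\par
Let $\overline\Phi\triangleq\frac12(\Phi_++\Phi_-)$. Lemma \ref{two}(i) gives $Q\gtrsim-\tau^2\chi\overline\Phi$. After the change of variables $X\mapsto x_\pm$, the contribution of $m_1$ to \eqref{sym} is at least
$$-C_*\theta\int\chi\Phi\int m_1(x+\tfrac s2,s)\,ds\,dy .$$
Here $C_*$ is a numerical constant which does not depend on $\delta$. We now fix $\delta\triangleq1/(2C_*)$. By Lemma \ref{split}(iii), this contribution is at least $-\theta\int(\kappa\rho+CE_h)\chi\Phi\,dy$.

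\noindent\underline{Step 3. The smooth part $m_0$.}\par
Here $|\tau|\le e^{-h}$, so Lemma \ref{two}(ii) applies if $h_0$ is large. With the function $H$ of that lemma, the contribution of $m_0$ is at least
$$-\iint m_0\chi b\,\frac{\Phi_+-\Phi_-}s\,ds\,dX+\theta\iint m_0\chi\big(H-Ce^{-h/2}\big)\overline\Phi\,ds\,\frac{dX}X .$$
Let $G\triangleq m_0\chi b$, so that $\int G\,ds=\chi V$. The first term equals
$$\int\Phi(x)\int\frac{G(x+\frac s2,s)-G(x-\frac s2,s)}s\,ds\,dx=\int(\chi V)'\Phi\,dy+O\Big(e^{-h/2}\int\rho\chi\Phi\,dy\Big),$$
by Taylor's formula and Lemma \ref{split}(i). In the second term we have $|H|+|H'|\lesssim e^{h/5}$. The same change of variables shows that this term equals $\theta\int DH\chi\Phi\,dy$, up to an error of the same size. Finally,
$$H\ge\frac92b-\frac{(4+b)^2}4-C(1+b)^2\Big(\theta+\frac{|\chi'|}\chi\Big),\qquad\frac92b-\frac{(4+b)^2}4=\frac b2-\frac{(4-b)^2}4 .$$
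Together with Steps 1 and 2, this proves \eqref{TI}.
\end{proof}

\section{Proof of Blow-up}

In this chapter $L$ is large and $\theta\triangleq1/L$. By the conservation laws, $\int_y^{y+1}x^{9/2}f\,dy\le K(f_{\rm in})e^{-|y|/2}$. If $L$ is large depending on $f_{\rm in}$, H\"older's inequality gives
\begin{equation}\label{upper}
\|\Phi(t)\|_{L^2([y,y+1])}\le2e^{-|y|/(2L)},\qquad\text{and hence}\qquad\int\Phi(t)\,dy\le C_2L,
\end{equation}
for all $t<T^*$, with an absolute constant $C_2$. In particular, $\int g\Phi\,dy\lesssim\int g\,e^{-|y|/(2L)}dy$ whenever $g\ge0$ varies by a bounded factor on unit intervals. By \eqref{rho}, this applies to $\rho$, $\rho'$ and $E_h$. We use this fact without further comment.

\subsection{Creation of a Tail}

\begin{prop}\label{seed}
There is an absolute constant $c_0>0$ such that the following holds for all $L$ large enough, depending on $f_{\rm in}$. If $T<T^*$ and $\Lambda(T)\ge L$, then there is a time $t_L\le T$ with
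$$\Lambda(t_L)\le L,\qquad\int\chi_{L,2L}\,\Phi(t_L)\,dy\ge c_0L .$$
\end{prop}

\begin{proof}
\noindent\underline{Step 1. A moving window.}\par
Let $Y(t)\triangleq Y_0+C_1\Lambda(t)$ and $h\triangleq Y^{1/10}$. Here $C_1\ge1$ is a large absolute constant, and $Y_0$ is large depending on $f_{\rm in}$. For $y\ge Y/4$, Lemma \ref{speed} gives
$$\rho_\infty-\rho(y)\le Ke^{-cY_0/4}.$$
Since $\rho_\infty\ge c_*$, Lemma \ref{split}(ii) shows that $D\ge\frac12\kappa\rho_\infty$ for $y\ge Y/3$.

Fix $0\le\zeta\in C_c^\infty((\frac13,4))$ with $\zeta(r)=r$ on $[\frac12,3]$. We apply Proposition \ref{transport} with
$$\chi=\chi_{Y,2Y},\qquad V=\dot Y\zeta(y/Y).$$
Since $\dot Y=C_1\rho_\infty$, Lemma \ref{split}(i) shows that $b=V/D$ is bounded in $C^2$ by an absolute constant.

\noindent\underline{Step 2. The differential inequality.}\par
By \eqref{chi},
$$|\partial_t\chi+V\chi'|=|(V-\dot Y)\chi_1-(V-2\dot Y)\chi_2|\lesssim\frac{\dot Y}Y\sum_{j=1,2}|y-jY|e^{-|y-jY|}.$$
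Moreover $V'=\dot Y/Y$ on $[Y/2,3Y]$, and $|V'|\lesssim\dot Y/Y$ everywhere. So the first integral in \eqref{TI} is at least $(\mathcal F-C)\dot Y/Y$. The functions $V,D,\rho,E_h,|\gamma|$ are all $\lesssim\dot Y$, and $e^{-h/2}\mathcal F\lesssim e^{-h/2}Y\lesssim1/Y$. Therefore
$$\dot{\mathcal F}\ge\frac{\dot Y}Y(\mathcal F-C_3)-C_3\theta\dot Y\mathcal F,\qquad\text{that is,}\qquad\frac d{dt}\Big(e^{C_3\theta Y}\frac{\mathcal F}Y\Big)\ge-C_3e^{C_3\theta Y}\frac{\dot Y}{Y^2},$$
with an absolute constant $C_3$.

\noindent\underline{Step 3. The initial value.}\par
Enlarge $Y_0$ so that $C_3e^{C_3}/Y_0\le\frac1{10}$ and $e^{Y_0}\ge\alpha$, with $\alpha$ as in Lemma \ref{pos}. Fix $t_0\in(0,T^*)$. On $[Y(t_0),2Y(t_0)]$ we have $\chi\ge\frac14$, and $\Phi(t_0)\to1$ almost everywhere as $L\to\infty$. By Fatou's lemma, $\mathcal F(t_0)\ge\frac15Y(t_0)$ for large $L$.

We may assume $L\ge Y(t_0)$. Since $Y$ is strictly increasing and $Y(T)\ge L$, there is $t_L\in[t_0,T]$ with $Y(t_L)=L$. On $[t_0,t_L]$ we have $\theta Y\le1$, so Step 2 gives
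$$e^{C_3}\frac{\mathcal F(t_L)}L\ge\frac15-\frac1{10}.$$
Since $\Lambda(t_L)\le Y(t_L)=L$, the proposition holds with $c_0=e^{-C_3}/10$.
\end{proof}

\subsection{Growth of the Tail}

\begin{prop}\label{growth}
Let $A\ge2$ and $\chi=\chi_{L,AL}$. If $L$ is large enough, depending on $f_{\rm in}$, then
$$\dot{\mathcal F}\ge\frac\kappa L\rho(t,L)\,\mathcal F-C_4\big(e^{-A/2}+L^{-1/10}\big)\rho(t,2AL),$$
where $C_4$ is an absolute constant.
\end{prop}

\begin{proof}
Let $h\triangleq L^{1/10}$ and $\overline\rho\triangleq\rho(t,2AL)$. For $y\ge AL$ we have $\chi\le e^{AL-y}$ and $\rho\le\overline\rho\,e^{(y-AL)/2}$. Together with \eqref{upper} and Lemma \ref{rate}(iii), this gives
\begin{equation}\label{ints}
\int\rho\,\chi\Phi\,dy\lesssim L\overline\rho,\qquad\int|\gamma|\chi\Phi\,dy\lesssim\int\rho'\chi\,dy\lesssim\overline\rho,\qquad\int E_{2h}\,\chi\Phi\,dy\lesssim h\overline\rho .
\end{equation}

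\noindent\underline{Step 1. Choice of the velocity.}\par
Fix a smooth nondecreasing function $G$ with bounded derivatives, such that $G=0$ on $[0,1]$ and $r-2\le G(r)\le r$. Let $\zeta$ be a unit-scale cutoff which equals $1$ for $y\le AL+h$ and $0$ for $y\ge AL+h+1$. Set
$$V(y)\triangleq4\kappa\,\zeta(y)\,\frac{\overline\rho}h\,G\Big(\frac{h\rho(y-2h)}{\overline\rho}\Big).$$
This function has compact support, and on its support $\rho(y-2h)\ge\overline\rho/h\ge\rho(y+h)/h$. There Lemma \ref{split}(iv) gives $D\gtrsim h^{-3}\overline\rho$. Let $b\triangleq V/D$ on this support and $b\triangleq0$ elsewhere. By \eqref{rho} and Lemma \ref{split}(i), the $C^2$ norm of $b$ is at most a fixed power of $h$. Hence Proposition \ref{transport} applies. We also have
\begin{equation}\label{crude}
(1+b)^2D\lesssim\rho+h^3\overline\rho .
\end{equation}

Since $G$ and $\rho$ are nondecreasing, \eqref{chi} gives $(\chi V)'\ge-C\overline\rho\,e^{-|y-AL|}$. By \eqref{upper}, the first integral in \eqref{TI} is at least $-Ce^{-A/2}\overline\rho$.

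\noindent\underline{Step 2. The main term.}\par
Let $\mathcal B\triangleq\frac V2-\frac D4(4-b)^2-\kappa\rho$. Call $y$ good if $y\le AL+h$ and $E_{2h}(y)\le\overline\rho/h^2$. At a good point, Lemma \ref{split}(ii) and the definition of $V$ give
$$|D-\kappa\rho|\lesssim\overline\rho/h^2,\qquad|V-4\kappa\rho|\lesssim\overline\rho/h .$$
If $V(y)>0$, then $\rho\ge\overline\rho/h$, so $D\gtrsim\overline\rho/h$ and $D(4-b)^2=(4D-V)^2/D\lesssim\overline\rho/h$. If $V(y)=0$, then $D(4-b)^2=16D\lesssim\overline\rho/h$. Thus $\mathcal B\ge\kappa\rho-C\overline\rho/h$ at good points.

At the other points we use \eqref{crude}. This gives, for all $y$,
$$\mathcal B\ge\kappa\rho-C\frac{\overline\rho}h-Ch^5E_{2h}-C(\rho+h^3\overline\rho)\one_{y>AL+h}.$$
By \eqref{ints} and \eqref{upper},
$$\theta\int\mathcal B\,\chi\Phi\,dy\ge\frac\kappa L\int\rho\,\chi\Phi\,dy-C\Big(\frac1h+\frac{h^6}L\Big)\overline\rho .$$
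Since $\rho$ is increasing and $\int_{y\le L}\chi\Phi\,dy\lesssim1$, we have $\int\rho\chi\Phi\,dy\ge\rho(L)(\mathcal F-C)$.

\noindent\underline{Step 3. The error term.}\par
By \eqref{ints}, \eqref{crude} and \eqref{chi},
$$\int\mathcal E\,\chi\Phi\,dy\lesssim\Big(\frac{h^3}L+Le^{-h/2}\Big)\overline\rho\lesssim\frac{\overline\rho}h .$$
Adding the three steps and recalling that $L=h^{10}$, we obtain the proposition.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Existence, uniqueness and the conservation laws are in Theorem \ref{lwp}.

\noindent\underline{Step 1. Choice of constants.}\par
Let $C_0\triangleq1+2C_2/(\kappa c_0)$. Choose first $A\ge2$ and then $L_0\geq1$ so large that
\begin{equation}\label{choice}
4C_0C_4A\big(e^{-A/2}+L_0^{-1/10}\big)\le\frac{c_0}2,
\end{equation}
and so that \eqref{upper} and Propositions \ref{seed} and \ref{growth} hold for all $L\ge L_0$. For $T<T^*$ define
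$$\mathcal R(T)\triangleq\sup_{L\ge L_0}\frac1L\int_0^T\rho(t,L)\,dt .$$
Since $\rho\le\rho_\infty$, the function $\mathcal R$ is finite and continuous, and $\mathcal R(0)=0$.

\noindent\underline{Step 2. We prove that $\mathcal R(T)\le2C_0$ implies $\mathcal R(T)\le C_0$.}\par
Fix $L\ge L_0$. If $\Lambda(T)<L$, then $\int_0^T\rho(t,L)\,dt\le L\le C_0L$. Otherwise let $t_L$ be given by Proposition \ref{seed}, and let $\mathcal F=\int\chi_{L,AL}\Phi\,dy$. Since $\chi_{L,AL}\ge\chi_{L,2L}$, we have $\mathcal F(t_L)\ge c_0L$.

By assumption, $\int_0^T\rho(t,2AL)\,dt\le4C_0AL$. Proposition \ref{growth} and \eqref{choice} then give
$$\mathcal F(t)\ge\frac{c_0L}2+\frac\kappa L\int_{t_L}^t\rho(t',L)\mathcal F(t')\,dt',\qquad t_L\le t\le T .$$
In particular $\mathcal F\ge c_0L/2$ on this interval. Inserting this bound in the integral and using \eqref{upper}, we find
$$C_2L\ge\mathcal F(T)\ge\frac{\kappa c_0}2\int_{t_L}^T\rho(t,L)\,dt .$$
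The interval $[0,t_L]$ contributes at most $\Lambda(t_L)\le L$. Hence $\int_0^T\rho(t,L)\,dt\le C_0L$, as claimed.

\noindent\underline{Step 3. The lifespan is finite.}\par
By continuity, $\mathcal R(T)\le C_0$ for all $T<T^*$. Lemma \ref{rate}(iv) now yields
$$c_*T\le\int_0^T\rho(t,L_0)\,dt\le C_0L_0 .$$
Therefore $T^*\le C_0L_0/c_*$. This proves (i), and (ii) follows from Theorem \ref{lwp}.

\noindent\underline{Step 4. The moment is unbounded.}\par
Suppose that (iii) fails. Then $\mathcal M$ is bounded on $[0,T^*)$. By \eqref{c3}, \eqref{apriori} and Gronwall's inequality for $\log(2+\|f\|_{L^\infty})$, the norm $\|f\|_{L^\infty}$ is bounded as well. Hence $\rho_\infty\le\|f\|_{L^\infty}\mathcal M$ is bounded, which contradicts (i) and (ii).
\end{proof}

\section{Auxiliary Results}

\subsection{The Reduced Kernel}
\ \par
Consider resonant quartets with
$$\omega_0=X+\tfrac s2,\qquad\omega_3=X-\tfrac s2,\qquad\omega_1=z-\tfrac s2,\qquad\omega_2=z+\tfrac s2,$$
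and write $p_j=r_j(\cos\varphi_j,\sin\varphi_j)$, where $r_j=\omega_j^2$. Define
\begin{equation}\label{Wdef}
W(X,z,s)\triangleq c\,\one_{|s|<|X-z|}\prod_{j=0}^3\omega_j^6\int\mathcal N^2\,\delta(p_0+p_1-p_2-p_3)\,d\varphi_0\cdots d\varphi_3,
\end{equation}
with $W=0$ unless all $\omega_j$ are positive. The symmetries of $\mathsf T$ give the symmetries of $W$. Polar coordinates in \eqref{eq}, followed by $s\mapsto-s$, give \eqref{red} and \eqref{Jg} for a suitable constant $c>0$.

The kernel $W$ is homogeneous of degree $20$. So we may assume
$$z=1,\qquad X=1/\eps>1,\qquad s=\eps\sigma .$$
Let $q\triangleq p_0-p_3=p_2-p_1$ and $\lambda\triangleq|q|^2/4$. The triangle inequality gives $X|s|\le|q|/2\le1+s^2/4$. Combined with $X>1+|s|$, this yields
\begin{equation}\label{supp}
|s|\le\tfrac23,\qquad|\sigma|\le\tfrac{10}9,\qquad\sigma^2\le\lambda .
\end{equation}

The expansion in the next lemma was found by Zakharov and Geogjaev \cite{Zak,GZ}, and the upper bound was proved by Pan and Wu \cite{PW}. We include a proof because we need a uniform remainder.

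\begin{lemma}\label{expand}
The function $\mathcal N$ extends continuously to all quartets of nonzero vectors. On the quartets above, $|\mathcal N|\lesssim\eps$ and
\begin{equation}\label{Nexp}
\Big(\frac{\mathcal N}{8\eps}\Big)^2=\Big(1-\frac{\sigma^2}\lambda\Big)(1-\lambda)^3+O(\eps).
\end{equation}
If $s=0$ and the four vectors point in the same direction, then $\mathcal N=-8\eps$.
\end{lemma}

\begin{proof}
The denominators in \eqref{T} satisfy
$$(\omega_i+\omega_j)^2-|p_i+p_j|\ge2\omega_i\omega_j,\qquad|p_i-p_j|-(\omega_i-\omega_j)^2\ge2|\omega_i-\omega_j|\min(\omega_i,\omega_j).$$
This proves the continuity, and hence the bounds when $\eps\gtrsim1$. For parallel vectors with $s=0$ one finds $N_{01|23}=4$, $N_{02|13}=8-8\eps$ and $N_{03|12}=0$. It remains to treat small $\eps$.

\noindent\underline{Step 1. Geometry.}\par
Rotate so that $\varphi_0=-\varphi_3=\phi$ with $\phi$ small, and write $\varphi_1=\alpha-\beta$, $\varphi_2=\alpha+\beta$. The two components of $p_0-p_3=p_2-p_1$ give
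\begin{equation}\label{geo}
\phi=\eps^2\cos\alpha\sin\beta+O(\eps^3),\qquad\sigma(1+O(\eps))=-\sin\alpha\sin\beta .
\end{equation}
Also $\lambda=s^2+r_1r_2\sin^2\beta$ and $s^2\le\eps^2\lambda$. Hence $\sin^2\beta=\lambda(1+O(\eps^2))$ and $\sin^2\alpha=\sigma^2/\lambda+O(\eps)$. It is therefore enough to prove
\begin{equation}\label{ZG}
\mathcal N=-8\eps\cos\alpha\cos^3\beta+O(\eps^2).
\end{equation}

\noindent\underline{Step 2. The term $N_{01|23}$.}\par
Let $a\triangleq a_{01}$, $a'\triangleq a_{23}$, $n\triangleq1-\frac12(a+a')$ and $k\triangleq(1-a)(1-a')$. Put $\Sigma\triangleq(X+1)^2$ and $d\triangleq\Sigma-|p_0+p_1|$. Expanding $|p_0+p_1|=|p_2+p_3|$ in two ways gives
$$d=2\omega_0\omega_1+r_1a+O(\eps^2)=2\omega_2\omega_3+r_2a'+O(\eps^2).$$
It follows that
\begin{align*}
N_{01|23}&=(2-a)(2-a')+4\Sigma\Big[\frac a{d-r_2a'}+\frac{a'}{d-r_1a}-\frac{aa'}d\Big]+O(\eps^2)\\
&=1+2n+k+\frac{4\Sigma}d(1-k)+\Big[\frac{8\Sigma}{d^2}+\frac{8\Sigma}{d^3}(1-n)\Big](1-2n+k)+O(\eps^2).
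\end{align*}
Average the two formulas for $d$ and use $a'-a=-2\sigma+O(\eps)$. This gives $d=\frac2\eps+1-n-\eps\sigma^2+O(\eps^2)$. Thus, up to $O(\eps^2)$,
$$\frac{4\Sigma}d=\frac2\eps+3+n+\eps\Big(\frac{(1+n)^2}2+\sigma^2\Big),\qquad\frac{8\Sigma}{d^2}=2+2\eps(1+n),\qquad\frac{8\Sigma}{d^3}=\eps .$$
With $\Xi\triangleq(1-k)\big(\frac{1+n^2}2+\sigma^2\big)+3+3k-2n^2$, which is even in $n$, we obtain
\begin{equation}\label{N01}
N_{01|23}=\frac2\eps(1-k)+6-n-nk+\eps(\Xi-4n)+O(\eps^2).
\end{equation}

\noindent\underline{Step 3. The other two terms.}\par
The same computation applies to $N_{02|13}$, now with $\Sigma=(X-1)^2$ and
$$d=-2\omega_0\omega_2+r_2a_{02}+O(\eps^2)=-2\omega_1\omega_3+r_1a_{13}+O(\eps^2).$$
It gives \eqref{N01} with $(\eps,n,k)$ replaced by $(-\eps,\widetilde n,\widetilde k)$, where $\widetilde n,\widetilde k$ are formed from $a_{02},a_{13}$. By \eqref{geo}, $n=\cos\alpha\cos\beta+O(\eps^2)$, $\widetilde n=-n+O(\eps^2)$, and
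$$\widetilde k-k=\cos(\varphi_2-\phi)\cos(\varphi_1+\phi)-\cos(\varphi_1-\phi)\cos(\varphi_2+\phi)=\sin2\beta\sin2\phi=4\eps^2n\sin^2\beta+O(\eps^3).$$
Finally $N_{03|12}=O(\eps^2)$. Indeed, $2-a_{03}=O(\eps^4)$, $\Sigma_{03}=s^2$, and $|q|-s^2\ge2|s|\min(\omega_0,\omega_3)$. Summing the three terms,
$$\mathcal N=\frac2\eps(\widetilde k-k)-8\eps n+O(\eps^2)=-8\eps n\cos^2\beta+O(\eps^2),$$
which is \eqref{ZG}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
The image of $d\varphi_0d\varphi_3$ under $q=p_0-p_3$ has the density
$$4\big[(|q|^2-(r_0-r_3)^2)((r_0+r_3)^2-|q|^2)\big]^{-1/2}.$$
It comes in equal parts from two mirror configurations. The same holds for $q=p_2-p_1$. Let $\overline{\mathcal N^2}$ be the mean of $\mathcal N^2$ over the four resulting configurations, and set
$$\lambda_1\triangleq s^2,\qquad\lambda_2\triangleq\sigma^2,\qquad\lambda_3\triangleq(1+s^2/4)^2,\qquad\lambda_4\triangleq(X^2+s^2/4)^2 .$$
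The integral in \eqref{Wdef} is a constant times $\int_{\lambda_2}^{\lambda_3}\overline{\mathcal N^2}\prod_j|\lambda-\lambda_j|^{-1/2}d\lambda$ if $\lambda_2<\lambda_3$, and it vanishes if $\lambda_2>\lambda_3$. Substituting $\lambda=\lambda_2+t(\lambda_3-\lambda_2)$, we find on the support of $W$
\begin{equation}\label{Psi}
\Psi=\int_0^1\Theta\,dt,\qquad\Theta\triangleq\frac{c\,(1-s^2/4)^6(1-\eps^2s^2/4)^6\;\eps^{-2}\,\overline{\mathcal N^2}}{\sqrt{t(1-t)(\lambda-\lambda_1)\,\eps^4(\lambda_4-\lambda)}} .
\end{equation}

\noindent\underline{Proof of (K1).} The support is given by \eqref{supp}. The condition $|s|<X-1$ implies $1-\eps\gtrsim|\sigma|$. Hence $\lambda_2-\lambda_1\gtrsim|\sigma|^3$ and $\eps^4(\lambda_4-\lambda_3)\gtrsim|\sigma|^3$, while $\lambda_3-\lambda_1\sim\eps^4(\lambda_4-\lambda_2)\sim1$. By Lemma \ref{expand},
\begin{equation}\label{Theta}
\Theta\lesssim\big[t(1-t)(t+|\sigma|^3)(1-t+|\sigma|^3)\big]^{-1/2}.
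\end{equation}
Integration in $t$ gives the logarithmic bound.

\noindent\underline{Proof of (K2).} Since $\lambda_1\le\eps^2\lambda$, \eqref{Nexp} and \eqref{Psi} give, for small $\eps$ and $\sigma^2<\lambda_3$,
$$\Psi=c\int_0^1\frac{(1-\sigma^2/\lambda)(1-\lambda)^3+O(\eps)}{\sqrt{t(1-t)\lambda}}\,dt .$$
The function $\sigma^2\lambda^{-1/2}(1-\sigma^2/\lambda)(1-\lambda)^3$ is uniformly continuous on $\{\sigma^2\le\lambda\le2\}$ and vanishes at $\lambda=1$. Since $\lambda_3\to1$, this proves the uniform convergence to a continuous limit. For the lower bound, keep only the range $\frac12\le\lambda\le\frac34$ in \eqref{Psi}.

\noindent\underline{Proof of (K3).} By (K2), we may assume that $\eps$ is bounded below. If $\lambda$ is small and $\sigma^2\ll\lambda$, then all four vectors are nearly orthogonal to $q$. In one of the four configurations they point in nearly the same direction. By Lemma \ref{expand} and uniform continuity, $\mathcal N$ is then close to $-8\eps$, so it is nonzero.

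\noindent\underline{Proof of (K4).} The function $w$ is homogeneous of degree $17$, so it suffices to take $R=1$. By \eqref{Psi}, $w=\int_0^1\mathsf a(x,z,s,t)\,dt$ with $\mathsf a\ge0$. The function $\mathsf a$ is semialgebraic, since it is built from arithmetic operations, square roots and polynomial inequalities. By \eqref{Theta}, $\mathsf a\lesssim|s|^{-3/8}(t(1-t))^{-7/8}$ on $B_3\times(0,1)$. So $\mathsf a\in L^{9/8}$ on this set, and there
$$\|\mathsf a-\min(\mathsf a,M)\|_{L^1}\lesssim M^{-1/8}.$$
We use the following standard fact \cite[Chapter 3]{vdD}: the restriction of a fixed semialgebraic function to a line is piecewise monotone, with a number of pieces bounded independently of the line. Hence $\min(\mathsf a,M)$ has variation $O(M)$ on every line. It follows that
$$\int_{B_1}|w(\cdot+e)-w|\lesssim M^{-1/8}+M|e| .$$
The choice $M=|e|^{-8/9}$ finishes the proof.
\end{proof}

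\subsection{A Two-Point Inequality}
\ \par
We use the notation of Chapter 4. Thus $x_\pm=X(1\pm\frac\tau2)$, $\Phi_\pm=(x_\pm^{9/2}F_\pm)^\theta$, and $Q$ is given by \eqref{Q}.

\begin{lemma}\label{two}
Let $F_\pm>0$, $0<\theta\le\frac1{10}$ and $|\tau|\le\frac23$. The following hold with numerical constants.
\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item $Q\ge-C\tau^2\chi\overline\Phi$.
\item If $b\ge0$ and $(1+b)|\tau|\le c$, then
$$Q+\frac{\tau\chi b}\theta(\Phi_+-\Phi_-)\ge\tau^2\chi\overline\Phi\,\big[H-C(1+b)^3|\tau|\big],$$
where
$$H\triangleq\frac92b-\frac{(\beta+b)^2}{4(1-\theta)},\qquad\beta\triangleq4-\frac92\theta-\frac{\chi'}\chi .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r\triangleq\log(F_+/F_-)$ and $\widetilde\tau\triangleq\log(x_+/x_-)=\tau+O(|\tau|^3)$. Put $\alpha_\pm\triangleq\chi_\pm(X/x_\pm)^4$ and $l\triangleq\log(\alpha_-/\alpha_+)-\frac92\theta\widetilde\tau$. Then $l=\beta\tau+O(\tau^2)$ and $\sqrt{\alpha_+\alpha_-}=\chi e^{O(\tau)}$. With $g\triangleq\frac\theta2(r+\frac92\widetilde\tau)$, a direct computation gives
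$$Q=\frac{4\sqrt{\alpha_+\alpha_-}\;\overline\Phi}{\cosh g}\,\sinh\frac r2\,\sinh\frac{(1-\theta)r+l}2,\qquad\Phi_+-\Phi_-=2\overline\Phi\tanh g .$$
Thus $Q\ge0$ unless $|r|\le2|l|\lesssim|\tau|$, and in that case $|Q|\lesssim\tau^2\chi\overline\Phi$. This proves (i). For (ii), let $K$ be a large constant and take $c=1/K$.

\noindent\underline{Case 1. $|r|\ge K(1+b)|\tau|$.}\par
The product of the two hyperbolic sines is $\gtrsim r^2\cosh(r/4)$, and $|g|\le|r|/4$. So $Q\gtrsim\chi\overline\Phi r^2$. The second term on the left side is at most $2\chi\overline\Phi\,b|\tau||r|\le\frac2K\chi\overline\Phi r^2$ in absolute value. For large $K$, the left side is therefore at least $\frac92b\tau^2\chi\overline\Phi$, which suffices.

\noindent\underline{Case 2. $|r|\le K(1+b)|\tau|$.}\par
Here $|r|\le1$. By Taylor expansion, the left side equals
$$\chi\overline\Phi\Big[(1-\theta)r^2+(\beta+b)\tau r+\frac92b\tau^2+O\big((1+b)^3|\tau|^3\big)\Big].$$
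The minimum of the quadratic part over $r\in\R$ is $H\tau^2$. This proves (ii).
\end{proof}

\end{document}
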